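# Multiplicative Chaos for Non-Gaussian Fields via the Logarithmic Sobolev Inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the multiplicative chaos of log-correlated fields that are neither Gaussian nor sums of independent scales. The structural assumption is a logarithmic Sobolev inequality for exponential tilts, which holds for every convex perturbation of a log-correlated Gaussian field. Under an entropy condition with optimal threshold, the normalised exponentials converge in $L^1$. The limit does not depend on the mollifier and is stable under convergence in law. For stationary lattice fields in this class, a qualitative central limit theorem implies convergence to Gaussian multiplicative chaos in the entire subcritical phase.

**Contents.** 1 Introduction · 2 Preliminaries and main result · 3 Applications

## 1 Introduction

Kahane [Kah85] showed that a Gaussian field $\varphi$ on $\mathbb R^d$ with covariance $\log(1/|x-y|)+O(1)$ can be exponentiated. After regularisation, the measures
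$$\frac{e^{\gamma\varphi(x)}}{\mathbb E\, e^{\gamma\varphi(x)}}\,dx$$
have a non-zero limit exactly when $\gamma^2<2d$. This limit, Gaussian multiplicative chaos, does not depend on the regularisation [Sha16, Ber17]. The proofs rest on Gaussian comparison or on the Cameron–Martin formula.

For non-Gaussian fields there have been two general methods. The first assumes independent scales and uses martingales. It covers cascades [KP76], infinitely divisible fields [BM03, RSV14] and random Fourier series [Jun20, KK24, BG25]. The second assumes precise Gaussian asymptotics for joint exponential moments down to small distances [LOS18, CFLW21]; see [CL26] for a recent use. This is much more than a central limit theorem, and it only produces Gaussian limits. Neither method applies to a field that is merely known to be strongly log-concave. The absence of a general theory is pointed out in [Vih24].

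We give such a theory for fields whose exponential tilts satisfy a *logarithmic Sobolev inequality* in the Cameron–Martin norm of a log-correlated Gaussian field. Our main result, Theorem 2.5, says that the normalised exponential is uniformly close in $L^1$ to the exponential of a coarse average of the field. It requires only that tilting at a point costs less entropy per scale than choosing the point. The threshold in this condition is optimal (Proposition 2.7). In particular, Kahane's theorem holds for all $\gamma^2<2d$ and every field that is more log-concave than the Gaussian one.

Two consequences follow. The chaos of a continuum field exists, is independent of the mollifier, and is the limit of the chaos of its approximations (Section 3.1). For stationary lattice fields, a central limit theorem without any rate yields convergence to Gaussian multiplicative chaos up to the critical point *of the limiting field*, however large the logarithmic Sobolev constant is (Theorem 3.3).

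Replacing moment computations by a functional inequality and a deterministic estimate in Cameron–Martin directions is a technique used in [LOTT24, HS24] for regularity structures and in [GK23] for rough paths. The behaviour of chaos under Cameron–Martin shifts is central to [Sha16]. Our lower tail bound adapts a concentration argument for directed polymers [CH02], and the entropy condition is the analogue of the one in [KP76]. We treat neither critical nor complex parameters.

## 2 Preliminaries and main result

We work in finite dimension and prove estimates that do not depend on the dimension or on the cutoff. Limits are taken in Section 3.

### 2.1 Notation and preliminary results

Constants $C$ depend only on the parameters in the hypotheses in force, and never on the dimension $n$ or the cutoff $\varepsilon$ introduced below. A *modulus* is a non-decreasing function $\varpi:[0,\infty]\to[0,\infty]$ with $\varpi(0+)=0$. Relative entropy is denoted by $H(\cdot|\cdot)$.

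**Tilts.** Let $\omega$ be a random vector in $\mathbb R^n$ with law $\mathbb P$ and finite exponential moments. For $a\in\mathbb R^n$, set
$$\Lambda(a)=\log\mathbb E e^{a\cdot\omega},\qquad e_a=e^{a\cdot\omega-\Lambda(a)},\qquad \mathbb P^a=e_a\,\mathbb P .$$
Our structural assumption is

> **(LS)** For all $a\in\mathbb R^n$ and all $F\in C^1$ with $F,|\nabla F|\in L^2(\mathbb P^a)$, we have $\operatorname{Ent}_{\mathbb P^a}(F^2)\le 2\,\mathbb E^a|\nabla F|^2$.

It holds if $\mathbb P\propto e^{-|\omega|^2/2-W(\omega)}d\omega$ with $W:\mathbb R^n\to(-\infty,\infty]$ convex [BL00]. It is preserved by tilts, products and orthogonal projections. After rescaling $\omega$, it is also preserved by bounded changes of the log-density, so convexity is not necessary. We use the following standard consequences [BGL14, Ch. 5].

- *Poincaré inequality.* $\operatorname{Var}^aF\le\mathbb E^a|\nabla F|^2$. Hence $0\le\nabla^2\Lambda\le\mathrm{Id}$, and $\mathbb E^ae^{w\cdot(\omega-\mathbb E^a\omega)}\le e^{|w|^2/2}$ for all $w$.
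- *Entropy bounds.* For a probability measure $R$ with smooth positive density with respect to $\mathbb P^a$,
$$H(R|\mathbb P^a)\le\tfrac12\,\mathbb E_R\Big|\nabla\log\frac{dR}{d\mathbb P^a}\Big|^2,\qquad |\mathbb E_R\omega-\mathbb E^a\omega|^2\le 2H(R|\mathbb P^a).\tag{2.1}$$
- *Concentration.* For each $\eta>0$ there is $r=r(\eta)$ such that, with $B_r$ the open ball,
$$\mathbb P^a(S)\ge\eta\quad\Longrightarrow\quad\mathbb P^a(S+B_r)\ge1-\eta.\tag{2.2}$$

Write $D(a,a')=H(\mathbb P^a|\mathbb P^{a'})=\Lambda(a')-\Lambda(a)+(a-a')\cdot\nabla\Lambda(a)$. For $t\ge0$,
$$D(a+tw,a)=\int_0^t s\,w\cdot\nabla^2\Lambda(a+sw)w\,ds\le\tfrac12t^2|w|^2.\tag{2.3}$$
Both partial gradients of $D$ are bounded by $|a-a'|$. Therefore, with $\sigma=|z|+|z'|$,
$$|D(a+z,a'+z')-D(a,a')|\le\sigma(|a-a'|+\sigma).\tag{2.4}$$
The Hessian bound and Pinsker's inequality also give, for $q\ge1$,
$$\mathbb E^a\big[(e_{a+w}/e_a)^q\big]\le e^{q(q-1)|w|^2/2},\qquad \mathbb E|e_{a+w}-e_a|\le|w|.\tag{2.5}$$

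**Fields and cubes.** Let $Q=[0,1)^d$ and let $\mathcal D_j$ be its dyadic subcubes of side $2^{-j}$. The letters $b,c$ denote dyadic cubes, $|b|$ is the volume, and $\lambda_b$ is the uniform probability measure on $b$.

- For $c\subseteq b$, put $\ell(c,b)=\log(\operatorname{side}b/\operatorname{side}c)$, so that $|c|/|b|=e^{-d\ell(c,b)}$.
- A *field* is a bounded Borel map $u:Q\to\mathbb R^n$. It describes the random function $x\mapsto u_x\cdot\omega$. The coupling constant $\gamma$ is included in $u$.
- Put $u_b=\int u\,d\lambda_b$, and let $u^m$ be the field equal to $u_b$ on each $b\in\mathcal D_m$. The associated random measures are
$$M(dx)=e_{u_x}\,dx,\qquad M^m(dx)=e_{u^m_x}\,dx .$$
- The *energy* of a probability measure $\mu$ on $b$ is $\mathcal E_b(\mu)=\sum_{c\subseteq b}\mu(c)^2\ge1$.
- We call $\mu$ *$(\alpha,T)$-regular* if $\mu(c)\le Te^{-\alpha\ell(c,b)}$ for all $c\subseteq b$.

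The kernel $G(x,y)=u_x\cdot u_y$ is the covariance of a reference Gaussian field. It need not be the covariance under $\mathbb P$. For constants $K,A>0$, a cutoff $\varepsilon\in(0,1]$, a modulus $\varpi$ and $\delta\in(0,d]$, we consider four conditions:

> **(G1)** $\ |G(x,y)+K\log(|x-y|\vee\varepsilon)|\le A$.
>
> **(G2)** $\ |G(x,y)-G(x',y)|\le\varpi\big((|x-x'|+\varepsilon)/|x-y|\big)$ for $x\neq y$.
>
> **(E)** $\ |\int u\,d\mu-u_b|^2\le A\,\mathcal E_b(\mu)$ for every $b$ and every probability measure $\mu$ on $b$.
>
> **(KP)** $\ D(u_c,u_b)\le(d-\delta)\,\ell(c,b)+A$ for all $c\subseteq b$.

Condition (KP) is the entropy condition. It involves only the exponential moments of two cube averages at a time.

**Lemma 2.1.** *Condition (G1) implies (E), with a different constant. It also implies $|u_Q|\le C$ and $|u_c-u_b|^2\le K\ell(c,b)+C$. If $u$ satisfies (E) or (KP), then so does $u^m$, with the same constants.*

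*Proof.* Let $b$ have side $s$. We have $|\int u\,d\mu-u_b|^2=\iint G\,d(\mu-\lambda_b)^{\otimes2}$, and constants may be subtracted from $G$. If $s\le\varepsilon$, then $G$ has bounded oscillation on $b\times b$ and the integral is at most $C$. If $s>\varepsilon$, then on $b\times b$,
$$-C\le G(x,y)+K\log s\le K\log_+(s/|x-y|)+C .$$
In both cases,
$$\Big|\int u\,d\mu-u_b\Big|^2\le K\iint\log_+\frac{s}{|x-y|}\,d\mu\,d\mu+C .$$
Taking $\mu=\lambda_c$ gives the bound on $u_c-u_b$. For general $\mu$, the $\mu^{\otimes2}$-measure of $\{|x-y|\le s2^{-i}\}$ is at most $3^d\sum\mu(c)^2$, summed over the cubes of side $s2^{-i}$. Summing over $i\ge0$ gives (E). Also $|u_Q|^2=\iint G\le C$.

For the last claim, let $\mu^m$ be obtained by spreading $\mu$ uniformly inside each cube of $\mathcal D_m$. If $b$ has side at least $2^{-m}$, then $\int u^md\mu=\int u\,d\mu^m$, and $\mathcal E_b(\mu^m)\le\mathcal E_b(\mu)$ by Cauchy–Schwarz. On smaller cubes $u^m$ is constant. This proves (E) for $u^m$. Condition (KP) is inherited because $(u^m)_c=u_{c'}$, where $c'$ is the smallest cube containing $c$ of side at least $2^{-m}$. ∎

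The next lemma is deterministic. It says that Cameron–Martin functions are exponentially integrable, and uniformly approximable, with respect to regular measures.

**Lemma 2.2.** *Assume (G1) and (G2). Let $b\in\mathcal D_j$, let $\mu$ be $(\alpha,T)$-regular on $b$, and let $|h|\le r$. Put $f(x)=(u_x-u_b)\cdot h$ and $f_k(x)=(u^k_x-u_b)\cdot h$ for $k\ge j$. Then:*

1. *$\mu(e^{2|f|})\le C$ and $\mu(e^{2|f_k|})\le C$;*
2. *if $2^{-k}\ge\varepsilon$, then $|\log\mu(e^f)-\log\mu(e^{f_k})|\le\theta(k-j)$.*

*Here $\theta$ is non-increasing and tends to zero. Both $C$ and $\theta$ may depend on $\alpha,T,r$.*

*Proof.* Let $S\subseteq b$ have $\mu(S)=s>0$, and put $\mu_S=\mu(\cdot\,|S)$. Then
$$\mathcal E_b(\mu_S)\le\sum_{i\ge0}\min\{1,T2^{-\alpha i}/s\}\le C(1+\log(1/s)).$$
For $S=\{\pm f>t\}$, condition (E) gives $t^2\le|\mu_S(f)|^2\le C(1+\log(1/s))$. Hence $\mu(|f|>t)\le Ce^{-t^2/C}$. The same argument applies to $u^k$, which proves (1).

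For (2), put $m=k-j$ and $\Xi(x,y)=(u_x-u_x^k)\cdot(u_y-u_y^k)$. This is the average of
$$G(x,y)-G(x',y)-G(x,y')+G(x',y')$$
over $x',y'$ in the cubes of $\mathcal D_k$ containing $x,y$. Since $\varepsilon\le2^{-k}$, condition (G1) gives $|\Xi|\le C(1+\log_+(2^{-k}/|x-y|))$. If $m$ is large and $|x-y|>2^{m/2-k}$, then (G2) gives $|\Xi|\le2\varpi(C2^{-m/2})$. Regularity gives $\mu^{\otimes2}(|x-y|\le t2^{-j})\le Ct^\alpha$. Integrating $u-u^k$ against the sign of $f-f_k$, we obtain
$$\mu(|f-f_k|)^2\le r^2\iint|\Xi|\,d\mu\,d\mu\le C\varpi(C2^{-m/2})+C2^{-\alpha m/2}.$$
Now use $|e^f-e^{f_k}|\le|f-f_k|^{1/2}(e^f+e^{f_k})$, Cauchy–Schwarz and (1). By (1), both $\mu(e^f)$ and $\mu(e^{f_k})$ are at least $1/C$, so we may take logarithms. ∎

### 2.2 Main result

For a cube $b$, define the random measure
$$Y_b(dx)=\frac{\mathbf 1_b(x)\,M(dx)}{|b|\,e_{u_b}} .$$
Under $\mathbb P^{u_b}$ it has mean $\lambda_b$. We first bound its moments, uniformly in $b$.

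**Theorem 2.3.** *Assume (LS), (E) and (KP). There are $p\in(1,2]$, $\alpha>0$ and $C$, depending only on $d,A,\delta$, such that for every $b$,*
$$\mathbb E^{u_b}[T_b^p]\le C,\qquad\text{where } T_b=\sup_{c\subseteq b}e^{\alpha\ell(c,b)}Y_b(c).$$
*If also $|u_Q|\le A$, then $\mathbb E[M(Q)^q]\le C$ for $q=(1+p)/2$.*

*Proof.* Fix $b$ and write $Y=Y_b$ and $\widetilde{\mathbb P}=\mathbb P^{u_b}$. For $p\in(1,2]$, to be chosen below, and $c\subseteq b$, put
$$t_c=\widetilde{\mathbb E}[Y(c)^p],\qquad W_c=t_c^{-1}\sum_{c'\subseteq c}t_{c'}\ge1 .$$
We bound $t_c$ in terms of $W_c$, and then choose $c$ so that $W_c$ is bounded.

Fix $c$, write $\ell=\ell(c,b)$, and let $R=t_c^{-1}Y(c)^p\,\widetilde{\mathbb P}$. The variable $F=e^{d\ell}Y(c)$ has $\widetilde{\mathbb E}F=1$, so $\mathbb E_RF^{1-p}=1/\widetilde{\mathbb E}F^p$. Jensen's inequality gives $\log\widetilde{\mathbb E}F^p\le(p-1)\mathbb E_R\log F$. Since $H(R|\widetilde{\mathbb P})=p\,\mathbb E_R\log F-\log\widetilde{\mathbb E}F^p$, this is equivalent to
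$$pd\ell+\log t_c\le(p-1)H(R|\widetilde{\mathbb P}).\tag{2.6}$$

Put $w=u_c-u_b$ and $a=u_b+pw$. Condition (E) with $\mu=\lambda_c$ gives $|w|^2\le C(1+\ell)$. Let $\mu_c=Y|_c/Y(c)$. The density of $R$ with respect to $\mathbb P^a$ is proportional to $Y(c)^pe^{-pw\cdot\omega}$, so
$$\nabla\log\frac{dR}{d\mathbb P^a}=p\Big(\int u\,d\mu_c-u_c\Big).$$
As $p\le2$, we have $\mu_c(c')^2\le\mu_c(c')^p$, and therefore $\mathbb E_R\,\mathcal E_c(\mu_c)\le W_c$. By (2.1) and (E),
$$H(R|\mathbb P^a)\le2AW_c .$$
Changing the reference measure and using (2.1) and (2.3), we find
$$\begin{aligned}H(R|\widetilde{\mathbb P})&=H(R|\mathbb P^a)+D(a,u_b)+pw\cdot(\mathbb E_R\omega-\mathbb E^a\omega)\\&\le2AW_c+D(u_c,u_b)+\tfrac12(p^2-1)|w|^2+4|w|\sqrt{AW_c}.\end{aligned}$$
Choose $p$ so close to $1$ that the third term is at most $\delta(1+\ell)/4$. Young's inequality and (KP) then give $H(R|\widetilde{\mathbb P})\le(d-\delta/2)\ell+CW_c$. With $\kappa=(p-1)\delta/2$, inequality (2.6) becomes
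$$s_c:=t_c\,e^{(d+\kappa)\ell(c,b)}\le e^{CW_c}.\tag{2.7}$$

Because $u$ is bounded, (2.5) and Jensen's inequality give $t_c\le C_ue^{-pd\ell(c,b)}$ for some finite $C_u$. Since $d+\kappa<pd$, the numbers $s_c$ attain their maximum at some cube $c_*$. For $c'\subseteq c_*$, maximality gives
$$t_{c'}\le t_{c_*}e^{-(d+\kappa)\ell(c',c_*)},\qquad\text{hence}\qquad W_{c_*}\le\sum_{i\ge0}2^{-\kappa i}.$$
By (2.7), $s_c\le s_{c_*}\le C$ for all $c$, with $C$ independent of $C_u$.

With $\alpha=\kappa/(2p)$ we conclude that $\widetilde{\mathbb E}T_b^p\le\sum_ce^{\kappa\ell(c,b)/2}t_c\le C$. Finally, $\mathbb E M(Q)^q=\mathbb E^{u_Q}[Y_Q(Q)^qe_{u_Q}^{q-1}]$, which is bounded by Hölder's inequality and (2.5). ∎

**Remark 2.4.** Under (G1), Lemma 2.1 and (2.3) give $D(u_c,u_b)\le\frac K2\ell(c,b)+C$. Thus (KP) is automatic when $K<2d$, which for Gaussian $\omega$ is Kahane's range. In general $K$ only measures the quality of the functional inequality, and (KP) can hold for arbitrarily large $K$.

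We can now compare $M$ with its coarse version. For a bounded Borel function $F$ on $Q$, let $F_j$ be its average over the cubes of $\mathcal D_j$.

**Theorem 2.5.** *Assume (LS), (G1), (G2) and (KP). There is a function $\theta_*$ tending to zero at infinity, depending only on $d,K,A,\delta,\varpi$, such that whenever $j\le m$ and $2^{-m}\ge\varepsilon$,*
$$\mathbb E\sum_{b\in\mathcal D_j}|M(b)-M^m(b)|\le\theta_*(m-j).$$
*Consequently, for every bounded Borel function $F$,*
$$\mathbb E|M(F)-M^m(F)|\le2\|F-F_j\|_{L^1}+\|F\|_\infty\,\theta_*(m-j).\tag{2.8}$$

*Proof.* Estimate (2.8) follows from the first claim, because both measures have Lebesgue mean.

By Lemma 2.1, Theorem 2.3 applies to both $u$ and $u^m$. Fix $b\in\mathcal D_j$ with $j\le m$, and put $\widetilde{\mathbb P}=\mathbb P^{u_b}$. Let $Y,T_b$ and $Y',T_b'$ be the objects of that theorem for $u$ and $u^m$. Write
$$X=Y(b),\quad X'=Y'(b),\quad\mu=Y/X,\quad\mu'=Y'/X' .$$
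Both $X$ and $X'$ have mean one and bounded $p$-th moment under $\widetilde{\mathbb P}$. In the notation of Lemma 2.2, with $\mu,\mu'$ evaluated at $\omega$,
$$X(\omega+h)=X(\omega)\,\mu(e^f),\qquad X'(\omega+h)=X'(\omega)\,\mu'(e^{f_m}).\tag{2.9}$$

*Step 1: a good event.* By the Paley–Zygmund and Markov inequalities, $S_1=\{X\ge1/2,\ T_b\le T_1\}$ has probability at least $1/C$ for a suitable constant $T_1$. On $S_1$, the measure $\mu$ is $(\alpha,2T_1)$-regular. By (2.2), $\widetilde{\mathbb P}(S_1+B_r)\ge15/16$ for a constant $r$. By (2.9) and Lemma 2.2(1), $X\ge1/C$ on $S_1+B_r$. The same holds for $X'$. Hence there is a constant $T$ such that
$$S_0=\{X\wedge X'\ge1/T,\ \ T_b\vee T_b'\le T\}$$
has probability at least $3/4$. On $S_0$, both $\mu$ and $\mu'$ are $(\alpha,T^2)$-regular, and $|\log(X/X')|\le2\log T$.

*Step 2: if the shapes agree, so do the masses.* For $L\le m-j$, with sums over the cubes $c\in\mathcal D_{j+L}$ inside $b$, put
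$$\Delta_b=\widetilde{\mathbb E}\Big[\sqrt{XX'}-\sum_c\sqrt{Y(c)Y'(c)}\Big]=\tfrac12\,\widetilde{\mathbb E}\Big[\sqrt{XX'}\sum_c\big(\sqrt{\mu(c)}-\sqrt{\mu'(c)}\big)^2\Big].$$
We claim that for every $\eta\in(0,1)$ there are $L$ and $\eta'>0$, independent of $b$ and $m$, such that
$$j+L\le m\ \text{ and }\ \Delta_b\le\eta'\quad\Longrightarrow\quad\widetilde{\mathbb E}|X-X'|\le C\eta^{1-1/p}.\tag{2.10}$$

The parameters are chosen in the following order.

- Cover $[-2\log T,2\log T]$ by $J=J(\eta)$ intervals of length $\eta$. Let $r$ be given by (2.2) at level $\min\{\eta,1/(2J)\}$.
- Let $\theta$ be the function in Lemma 2.2 for $\alpha,T^2,r$. Choose $L$ with $3\theta(L)\le\eta$, and put $k=j+L$.
- For $|h|\le r$, the function $f_k$ is constant on the cubes of $\mathcal D_k$ and bounded by $Cr\sqrt{L+1}$. Choose $\zeta>0$ so that $\sum_c|\mu(c)-\mu'(c)|\le\zeta$ implies $|\log\mu(e^{f_k})-\log\mu'(e^{f_k})|\le\eta$.
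- Choose $\eta'$ so that $\Delta_b\le\eta'$ forces $S_2=S_0\cap\{\sum_c|\mu(c)-\mu'(c)|\le\zeta\}$ to have probability at least $1/2$. This is possible by Markov's inequality, since $\sqrt{XX'}\ge1/T$ on $S_0$.

Suppose $\Delta_b\le\eta'$. There is a number $z$ with $|z|\le C$ such that $S=S_2\cap\{|\log(X/X')-z|\le\eta\}$ has probability at least $1/(2J)$. Let $\omega\in S$ and $|h|\le r$. Apply Lemma 2.2(2) to $\mu$ at level $k$, and to $\mu'$ at levels $k$ and $m$. This gives
$$|\log\mu(e^f)-\log\mu'(e^{f_m})|\le3\theta(L)+\eta\le2\eta .$$
By (2.9), $|\log(X/X')-z|\le3\eta$ on $S+B_r$, a set of probability at least $1-\eta$. On its complement we use the $p$-th moment bounds, and obtain
$$\widetilde{\mathbb E}|X-e^zX'|\le C\eta^{1-1/p}.$$
Since $X$ and $X'$ have mean one, $|1-e^z|$ obeys the same bound. This proves (2.10).

*Step 3: choice of the scale.* The quantity $\rho_i=\mathbb E\sum_{b\in\mathcal D_i}\sqrt{M(b)M^m(b)}$ lies in $[0,1]$ and is non-increasing in $i$. For $i+L\le m$,
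$$\rho_i-\rho_{i+L}=\sum_{b\in\mathcal D_i}|b|\,\Delta_b .$$
If $m-j\ge L\lceil1/(\eta\eta')\rceil$, there is therefore an $i\in[j,m-L]$ with $\rho_i-\rho_{i+L}\le\eta\eta'$. The cubes of $\mathcal D_i$ with $\Delta_b>\eta'$ then have total volume at most $\eta$. By (2.10),
$$\mathbb E\sum_{b\in\mathcal D_i}|M(b)-M^m(b)|=\sum_{b\in\mathcal D_i}|b|\,\mathbb E^{u_b}|X-X'|\le C\eta^{1-1/p}+2\eta .$$
The triangle inequality gives the same bound for $\mathcal D_j$. ∎

**Remark 2.6.** Step 2 replaces the Cameron–Martin formula. It uses only that shifts act on $Y$ by multiplication, and that bounded shifts of a set of positive probability cover most of the space. We never need $\mathbb P$ to be quasi-invariant, so hard convex constraints are allowed.

The entropy threshold $d$ cannot be raised.

**Proposition 2.7.** *Assume (LS) and (G1), and suppose that $D(u_x,0)\ge(d+\delta)\log(1/\varepsilon)-A$ for all $x$. Then there are $s\in(0,1)$ and $\kappa>0$, independent of $\varepsilon$, such that $\mathbb E[M(Q)^s]\le C\varepsilon^\kappa$.*

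*Proof.* Partition $Q$ into dyadic cubes $c$ of side in $(\varepsilon/2,\varepsilon]$. By (G1), $|u_x-u_c|\le C$ for $x\in c$, and $|u_c|^2\le K\log(1/\varepsilon)+C$. Hence (2.4) gives $D(u_c,0)\ge(d+\delta/2)\log(1/\varepsilon)-C$, and (2.5) gives $\mathbb E^{u_c}Y_c(c)^2\le C$.

Let $t=1-s\in(0,1/2)$. Since $\log e_{u_c}=D(u_c,0)+u_c\cdot(\omega-\mathbb E^{u_c}\omega)$, Cauchy–Schwarz yields
$$\mathbb E M(c)^s=|c|^s\,\mathbb E^{u_c}\big[e_{u_c}^{-t}\,Y_c(c)^s\big]\le C|c|^s\exp\big(-tD(u_c,0)+t^2|u_c|^2\big).$$
Summing over $c$ gives $\mathbb E M(Q)^s\le C\varepsilon^{t\delta/2-Kt^2}$. Take $t$ small. ∎

## 3 Applications

Let $\varphi=(\varphi(a))$ be a linear family of random variables, indexed by a vector space with a positive semi-definite inner product. We say that $\varphi$ satisfies (LS) if, on every finite-dimensional subspace, $\varphi(a)=\iota(a)\cdot\omega$ for a linear map $\iota$ preserving inner products and a vector $\omega$ satisfying (LS). The notation of Section 2 then applies to such $a$.

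For centred families, this property survives convergence of the finite-dimensional laws and of the inner products, because exponential moments stay bounded.

### 3.1 Existence and stability of the chaos

Let $U$ be a bounded neighbourhood of $\overline Q$. Let $G$ be a positive semi-definite kernel on $U$ satisfying (G1) and (G2) off the diagonal, with $\varepsilon=0$. An example is $K\log(1/|x-y|)$ plus a uniformly continuous function.

Let $\varphi$ be indexed by $L^\infty(U)$ and satisfy (LS) for $\langle a,a'\rangle=\iint G(x,y)a(x)a'(y)\,dx\,dy$. This covers every centred limit of convex perturbations of the Gaussian field with covariance $G$, including limits that are singular with respect to that field.

Identify $\lambda_b$ with its density, and let $M^m(dx)=e_{\lambda_b}dx$ on $b\in\mathcal D_m$. For a bounded, compactly supported probability density $\rho$, put $\rho_\varepsilon=\varepsilon^{-d}\rho(\cdot/\varepsilon)$ and $M_{\rho,\varepsilon}(dx)=e_{\rho_\varepsilon(\cdot-x)}dx$. Integrals against this measure are understood in $L^1(\mathbb P)$.

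We use an immediate consequence of (G1):

> (★) Two probability densities bounded by $Cs^{-d}$, and supported in a common set of diameter $Cs$, are at distance $O(1)$.

**Theorem 3.1.** *Suppose that $D(\lambda_c,\lambda_b)\le(d-\delta)\ell(c,b)+A$ for all $c\subseteq b$. This is automatic if $K<2d$. Then there is a random measure $M_\varphi$, measurable with respect to $\varphi$, with $\mathbb E M_\varphi(dx)=dx$ and $M_\varphi(Q)\in L^q$ for some $q>1$. For every $\rho$ and every bounded Borel function $F$,*
$$\lim_{\varepsilon\to0}M_{\rho,\varepsilon}(F)=\lim_{m\to\infty}M^m(F)=M_\varphi(F)\qquad\text{in }L^1(\mathbb P).$$

*Proof.* The field equal to $\lambda_b$ on each $b\in\mathcal D_k$ satisfies (KP). It also satisfies (G1) and (G2) with cutoff $2^{-k}$ and constants independent of $k$. By (2.8), $M^m(F)$ is Cauchy in $L^1$. Almost sure convergence along a subsequence, for a countable dense set of continuous $F$, defines a measure $M_\varphi$ with Lebesgue mean. Approximation in $L^1(Q)$ identifies the limit for all bounded $F$. The moment bound follows from Theorem 2.3.

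Next, let $u$ be the average of $x\mapsto\rho_\varepsilon(\cdot-x)$ over the cubes of $\mathcal D_k$, where $2^{-k}\le\varepsilon$. This field satisfies (G1) and (G2) with cutoff $\varepsilon$ and uniform constants. By (★), $u_b$ is within $O(1)$ of $\lambda_{b'}$, where $b'$ is the smallest dyadic cube containing $b$ of side at least $\varepsilon$. By (2.4), (KP) holds with $\delta/2$ and a uniform constant. Thus (2.8) applies to $u$.

Translations are continuous in $L^2$, and $G$ is a bounded operator on $L^2$. By the second estimate in (2.5), we may therefore let $k\to\infty$. We find that (2.8) holds between $M_{\rho,\varepsilon}$ and the measure equal to $e_{\rho_\varepsilon*\lambda_b}dx$ on $b\in\mathcal D_m$. As $\varepsilon\to0$, the latter tends to $M^m$, again by (2.5). Now let $m\to\infty$ and then $j\to\infty$. ∎

**Corollary 3.2.** *Let $(\omega_N,u^{(N)})$ satisfy the assumptions of Theorem 2.5 with uniform constants and cutoffs tending to zero, and let $M_N$ be the associated measures. Suppose that the averages $(u^{(N)}_b\cdot\omega_N)_b$ converge in finite-dimensional laws to $(\varphi_b)_b$.*

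*Then $M_N$ converges in law, jointly with these averages, to a random measure that has Lebesgue mean and is a function of $(\varphi_b)_b$. If $\varphi_b=\varphi(\lambda_b)$ with $\varphi$ as in Theorem 3.1, the limit is $M_\varphi$.*

*Proof.* For fixed $b$, the averages are tight and uniformly sub-Gaussian, so their exponential moments converge. Hence $M_N^m$ converges in law, jointly with the averages, to the measure $M^m$ built from $(\varphi_b)_b$. By (2.8) and Fatou's lemma, $M^m(F)$ is Cauchy in $L^1$, which defines the limit as above. Since (2.8) is uniform in $N$, the limits in $N$ and $m$ can be exchanged. ∎

### 3.2 Stationary fields and Gaussian limits

Let $\varphi$ be a random function on $\mathbb Z^d$, defined up to an additive constant, with stationary increments. We may assume that it is centred. A *charge* is a finitely supported function $a$ on $\mathbb Z^d$ with sum zero. Put $\varphi(a)=\sum a(x)\varphi(x)$, and write $\tau_y$ for translation by $y\in\mathbb Z^d$.

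We assume (LS) for an inner product $\langle a,a'\rangle=\sum g(x-y)a(x)a'(y)$, where $g$ is even and
$$|g(x)+K\log(1+|x|)|\le A,\qquad|g(x)-g(x')|\le A\Big(\frac{|x-x'|}{1+|x|\wedge|x'|}\Big)^{1/2}.\tag{3.1}$$
Averaging the second bound over a cube of side $s\ge1$ shows that the convolution of $g$ with the uniform measure on that cube has increments at most $C(|x-x'|/s)^{1/2}$. Property (★) holds on the lattice for $s\ge1$.

Let $v^N_x$, for $x\in Q$, be the point mass at $\lfloor Nx\rfloor$ minus the uniform measure on $[0,N)^d\cap\mathbb Z^d$. By (3.1), the field $v^N$ satisfies (G1) and (G2) with $\varepsilon=1/N$ and uniform constants. We study
$$M_N^\gamma(dx)=\frac{e^{\gamma\varphi(v_x^N)}}{\mathbb E\,e^{\gamma\varphi(v_x^N)}}\,dx .$$
Let $\nu_i$ be uniform on $[0,2^i)^d\cap\mathbb Z^d$, and define
$$w_{i,m}=\nu_i-\nu_{i+m},\qquad\mathfrak h_0(t)=\limsup_{m\to\infty}\ \sup_{i\ge0}\frac{D(tw_{i,m},0)}{m\log2}.$$
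The exponent $\mathfrak h_0$ depends only on the one-dimensional laws of the variables $\varphi(w_{i,m})$.

**Theorem 3.3.** *Let $\gamma>0$.*

1. *If $\mathfrak h_0(\gamma)<d$, then the fields $\gamma v^N$ satisfy (KP) uniformly in $N$.*
2. *Suppose that $(\varphi(v_b^N))_b$ converges in finite-dimensional laws to $(\psi(\lambda_b-\lambda_Q))_b$. Here $\psi$ is the centred Gaussian field modulo constants with covariance $-\overline K\log|\mathsf B(x-y)|$, for some $\overline K>0$ and invertible matrix $\mathsf B$. If $\gamma^2\overline K<2d$, then $M_N^\gamma$ converges in law, jointly with these averages, to the Gaussian multiplicative chaos of $\gamma(\psi-\psi(\lambda_Q))$.*

The range in (2) is the whole subcritical phase of $\psi$, and it does not involve $K$.

To prove the theorem we must remove the coarse tilt that appears in (KP). Put $\Gamma=\gamma+1$. Let $\mathcal A_j$ be the set of finite sums $\sum_{k\ge j}t_kw_{k,1}$ with $|t_k|\le\Gamma$. The increment bound following (3.1) gives
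$$\|\tau_y\nu_k-\nu_k\|\le C(|y|2^{-k})^{1/4},\qquad|\langle w_{k,1},w_{k',1}\rangle|\le C2^{-|k-k'|/2}.$$
Consequently, for $a\in\mathcal A_j$,
$$\|\tau_ya-a\|\le C(|y|2^{-j})^{1/4},\qquad\|a\|^2\le C\,\#\{k:t_k\ne0\}.\tag{3.2}$$
For $|t|\le\Gamma$, define
$$\mathfrak h(t)=\limsup_{m\to\infty}\ \sup_{i\ge0,\ a\in\mathcal A_{i+m}}\frac{D(a+tw_{i,m},a)}{m\log2}.$$
By (2.3) and (3.2), $\mathfrak h$ is Lipschitz continuous and $\mathfrak h(0)=0$.

**Lemma 3.4.** *Let $|t|\le\Gamma$ and $\mathfrak h(t)<d$. There are $\delta>0$ and $C$, which may depend on $t$, with the following properties.*

1. *If $2^{j-1}<N\le2^j$ and $a\in\mathcal A_j$, then for all $c\subseteq b$,*
$$D(a+tv^N_c,\,a+tv^N_b)\le(d-\delta)\ell(c,b)+C.$$
2. *If $i\ge0$, $m\ge1$ and $a\in\mathcal A_{i+m}$, then*
$$|\Lambda(a+tw_{i,m})-\Lambda(a)-\Lambda(tw_{i,m})|\le C\sqrt m .$$

*Proof.* For (1), let $c\in\mathcal D_l$ and $b\in\mathcal D_{l'}$. Put $k=(j-l)_+$ and $k'=(j-l')_+$, and let $y=\lfloor Nx\rfloor$ for some $x\in c$. The charge $a'=a+t(\nu_{k'}-\nu_j)$ belongs to $\mathcal A_{k'}$. By (★) and (3.2), the charges
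$$\tau_{-y}(a+tv_b^N)\quad\text{and}\quad\tau_{-y}(a+tv_c^N)$$
are within $O(1)$ of $a'$ and $a'+tw_{k,k'-k}$, respectively. By stationarity and (2.4), the entropy in (1) is at most
$$D(a'+tw_{k,k'-k},a')+C\sqrt{1+k'-k}.$$
Since $(k'-k)\log2\le\ell(c,b)$, the definition of $\mathfrak h$ gives the claim.

For (2), put $j=i+m$, $w=tw_{i,m}$ and $\Theta(a)=\Lambda(a+w)-\Lambda(a)$. The Hessian bound shows that $\Theta$ is $\|w\|$-Lipschitz, and $\|w\|\le C\sqrt m$. For a finite set $S\subset\mathbb Z^d$, stationarity gives
$$\Theta_S(a):=\frac1{\#S}\sum_{y\in S}\big(\Lambda(a+\tau_yw)-\Lambda(a)\big)=\frac1{\#S}\sum_{y\in S}\Theta(\tau_{-y}a).$$
By (3.2), for $a\in\mathcal A_k$ and $S\subset[0,R)^d$,
$$|\Theta_S(a)-\Theta(a)|\le C\sqrt m\,(R2^{-k})^{1/4}.\tag{3.3}$$
The derivative of $\Theta_S$ at $a$ in the direction $a'$ is
$$\operatorname{Cov}^a(\varphi(a'),F),\qquad F=\frac1{\#S}\sum_{y\in S}\frac{e_{a+\tau_yw}}{e_a}.\tag{3.4}$$
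We remove the distant scales of $a$ by the Poincaré inequality, and the nearby ones by Theorem 2.3.

*Distant scales.* Let $k\ge j$, $R=2^{\lfloor(j+k)/2\rfloor}$ and $S=[0,R)^d\cap\mathbb Z^d$. The Poincaré inequality and (2.5) give
$$\operatorname{Var}^aF\le e^{\|w\|^2}\frac1{(\#S)^2}\sum_{y,y'\in S}|\langle\tau_yw,\tau_{y'}w\rangle| .$$
Each inner product is at most $Cm$ in absolute value. If $|y-y'|\ge C(2^jR)^{1/2}$, it is at most $C(2^j/R)^{1/4}$, by (3.1) and because $w$ has sum zero. The remaining pairs form a fraction at most $C(2^j/R)^{1/2}$ of all pairs. Hence $\operatorname{Var}^aF\le e^{Cm}2^{-(k-j)/8}$.

Integrating (3.4) along a segment and using (3.3) at its endpoints, we get, for $a\in\mathcal A_{k+1}$ and $|s|\le\Gamma$,
$$|\Theta(a+sw_{k,1})-\Theta(a)|\le e^{Cm}2^{-(k-j)/16}.$$
Summing over $k$, we find an integer constant $C_1$ such that
$$|\Theta(a)-\Theta(0)|\le C\qquad\text{for all }a\in\mathcal A_{j+C_1m}.\tag{3.5}$$

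*Nearby scales.* Now take $S=2^i\mathbb Z^d\cap[0,2^j)^d$ and $a\in\mathcal A_j$. Define a field by $u_x=\tau_yw$, where $y=2^i\lfloor2^mx\rfloor$. Then $F$ is the total mass of the measure associated with $u$, with $\mathbb P^a$ as the underlying law.

Let $u^\circ$ be the average of $tv^{2^j}$ over the cubes of $\mathcal D_m$. It satisfies $u^\circ_x=t(\tau_y\nu_i-\nu_j)$, so $\|u_x-u_x^\circ\|\le C$ and $u_Q^\circ=0$. By Lemma 2.1 and part (1), $u^\circ$ satisfies (E) and (KP) under $\mathbb P^a$. By (2.4), so does $u$, after decreasing $\delta$. The constants do not depend on $i,m,a$.

Theorem 2.3 now gives $\|F\|_{L^q(\mathbb P^a)}\le C$. By Hölder's inequality, the derivative (3.4) is at most $C\|a'\|$ in absolute value. Thus $\Theta_S$ is $C$-Lipschitz on the convex set $\mathcal A_j$.

Given $a\in\mathcal A_j$, delete its first $C_1m$ coefficients to obtain $a''\in\mathcal A_{j+C_1m}$. By (3.2), $\|a-a''\|\le C\sqrt m$. Together with (3.3), this gives $|\Theta(a)-\Theta(a'')|\le C\sqrt m$. Estimate (3.5) completes the proof. ∎

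*Proof of Theorem 3.3.* The set $I=\{t\in(-\Gamma,\Gamma):\mathfrak h(t)<d\}$ is open and contains $0$. We first show that $\mathfrak h=\mathfrak h_0$ on $I$.

For $a\in\mathcal A_{i+m}$, put $\chi_a(t)=\Lambda(a+tw_{i,m})-\Lambda(a)$. Then
$$0\le\chi_a''\le Cm,\qquad D(a+tw_{i,m},a)=t\chi_a'(t)-\chi_a(t).$$
Let $t\in I$, and let $s>0$ be so small that $t+s\in I$. Lemma 3.4(2) at these two points gives
$$|\chi_a'(t)-\chi_0'(t)|\le C_{t,s}\sqrt m+Csm .$$
Letting $m\to\infty$ and then $s\to0$ shows that $\mathfrak h(t)=\mathfrak h_0(t)$.

Under the assumption of (2), we next compute $\mathfrak h_0$ on $I$. Fix $t\in I$ and $m_0\geq1$. Repeated use of Lemma 3.4(2) gives
$$\Lambda(tw_{i,m})=\sum_{0\le l<\lfloor m/m_0\rfloor}\Lambda(tw_{i+lm_0,m_0})+O\big(m/\sqrt{m_0}+m_0\big).$$
We have $w_{k,m_0}=v_b^N$ for $N=2^{k+m_0}$ and $b=[0,2^{-m_0})^d$. The central limit theorem and the sub-Gaussian bound therefore give
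$$\lim_{k\to\infty}\Lambda(tw_{k,m_0})=\tfrac12t^2\operatorname{Var}\psi(\lambda_b-\lambda_Q)=\tfrac12t^2\overline K\,m_0\log2+O(1),$$
with an error bounded independently of $m_0$. All but $C(m_0)$ terms of the sum are within $1$ of this limit, and every term lies in $[0,Cm_0]$. Letting $m\to\infty$ and then $m_0\to\infty$, we obtain
$$\frac{\Lambda(tw_{i,m})}{m\log2}\longrightarrow\tfrac12t^2\overline K,\qquad\text{uniformly in }i .$$
Taking difference quotients as before gives $\mathfrak h_0(t)=t^2\overline K/2$ for $t\in I$.

Suppose now that $\mathfrak h(\gamma)\ge d$, and let $t_*\in(0,\gamma]$ be the first positive point at which $\mathfrak h=d$. By continuity,
$$d=\lim_{t\uparrow t_*}\mathfrak h_0(t).$$
In case (1), this limit is at most $\mathfrak h_0(\gamma)<d$, because $\mathfrak h_0$ is non-decreasing on $[0,\infty)$ by (2.3). In case (2), it is at most $\gamma^2\overline K/2<d$. Both are contradictions, so $\mathfrak h(\gamma)<d$. Lemma 3.4(1) with $a=0$ gives (KP) in both cases.

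In case (2), we conclude by Corollary 3.2. The field $\gamma(\psi-\psi(\lambda_Q))$ satisfies the assumptions of Theorem 3.1 with its own covariance as the kernel. The limit is thus the limit of its mollified exponentials, which is its Gaussian multiplicative chaos. ∎

### 3.3 Convex lattice models

Consider $\mathbb R^k$-valued heights, modulo constants, on the torus $(\mathbb Z/L\mathbb Z)^2$, with density proportional to
$$\exp\Big(-\frac\beta2\sum_{\{x,y\}:\,x\sim y}|\phi_x-\phi_y|^2-W_L(\phi)\Big),\qquad\beta>0.$$
Here $W_L$ is convex, takes values in $(-\infty,\infty]$, and is invariant under translations and under adding constants. No smoothness, symmetry or bound on the range is imposed. Let $\varphi$ be one coordinate of any infinite-volume limit point.

**Corollary 3.5.** *Let $\gamma>0$.*

1. *If $\gamma^2<8\pi\beta$, then $M_N^\gamma(Q)$ is bounded in $L^q$ for some $q>1$. Along every subsequence on which the cube averages of $\varphi$ converge in law, $M_N^\gamma$ converges jointly to a measure with Lebesgue mean that is a function of the limiting field.*
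2. *If $\varphi$ satisfies the central limit theorem in Theorem 3.3(2), then $M_N^\gamma$ converges to Gaussian multiplicative chaos whenever $\gamma^2\overline K<4$.*

*Proof.* The torus measures are convex perturbations of the discrete free field. Passing to the limit, $\varphi$ satisfies (LS) with $g=-\mathfrak a/(4\beta)$, where $\mathfrak a$ is the potential kernel of simple random walk. The expansion $\mathfrak a(x)=\frac2\pi\log|x|+\text{const}+O(|x|^{-2})$ from [LL10, Sec. 4.4] gives (3.1) with $K=1/(2\pi\beta)$. Part (1) follows from Remark 2.4, Theorem 2.3 and Corollary 3.2. Part (2) is Theorem 3.3(2). ∎

The range in (1) is optimal over this class, as the case $W_L=0$ shows.

As an illustration of (2), take the scalar Ginzburg–Landau measure of zero slope [FS97], with an even potential $V\in C^2$ satisfying $0<\inf V''\le\sup V''<\infty$. For every smooth compactly supported vector field $f$, the sum $N^{-1}\sum_xf(x/N)\cdot\nabla\varphi(x)$ converges in law to the corresponding statistic of a Gaussian free field [NS97, GOS01]; see [BCS26, Sec. 1.2] for this formulation.

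This convergence extends to cube averages. Indeed, $\lambda_b-\lambda_Q$ is an $L^2$-limit of divergences of such vector fields, supported in a fixed ball. By the Poincaré inequality and (3.1), the variance of the error is bounded by a multiple of its squared $L^2$-norm, uniformly in $N$. Thus (2) applies to this model without the harmonic coupling or the quantitative homogenisation used to study its extremes in [BW20, SWZ24].
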